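# Tight bounds for monotone dualization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fredman and Khachiyan showed in 1996 that the duality of two hypergraphs, or equivalently of two monotone DNFs, can be tested in time $n^{O(\log n/\log\log n)}$. They left open whether polynomial time suffices. We show that it does not, unless the Exponential Time Hypothesis fails, and we determine the exponent up to a constant factor. The problem can be solved in time $n^{O(\sqrt{\log n/\log\log n})}$, and under that hypothesis it cannot be solved in time $n^{o(\sqrt{\log n/\log\log n})}$. The same bounds hold for listing the minimal transversals of a hypergraph.

## 1 Introduction

Listing the minimal sets that meet every member of a given family is a basic task in Boolean logic, database theory and data mining (see the survey [6]). Such sets are called *minimal transversals*, and we write $\mathrm{Tr}(\mathcal G)$ for the family of minimal transversals of a hypergraph $\mathcal G$. This family can be exponentially large, so the running time is measured in terms of input and output together. Whether a polynomial bound is possible was already asked by Johnson, Yannakakis and Papadimitriou [12].

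The corresponding decision problem, Dual, takes two hypergraphs $\mathcal F,\mathcal G$ on a set $V$ and asks whether $\mathcal F=\mathrm{Tr}(\mathcal G)$. Its size is $n=|V|+|\mathcal F|+|\mathcal G|$. In logical terms, it asks whether a monotone DNF and a monotone CNF define the same function. Bioch and Ibaraki [2] showed that Dual is in P if and only if minimal transversals can be listed in output-polynomial time. Many other equivalent problems appear in [4].

Fredman and Khachiyan [7] solved Dual in time $n^{O(\log n/\log\log n)}$, which makes coNP-completeness very unlikely. Later it was shown that $O(\log^2 n)$ nondeterministic bits suffice to refute duality [5, 14, 8]. Polynomial algorithms were found for several classes, including hypergraphs of bounded degeneracy [5] and of bounded VC-dimension [17]. For general instances, however, the bound of [7] is the best one known to us. The superpolynomial lower bounds we know of concern particular algorithms [9, 18].

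We prove a lower bound for all algorithms, assuming the Exponential Time Hypothesis (ETH).

**Theorem 1.** *If ETH holds, then there is $\varepsilon>0$ such that Dual cannot be solved in time $O\big(n^{\varepsilon\sqrt{\log n/\log\log n}}\big)$. In particular, Dual is not in P.*

The general plan, a subexponential reduction combined with ETH, follows the work of Idziak, Kawałek, Krzaczkowski and Weiß [10] on equations over solvable groups. Their conjunction gadget, an iterated commutator, has size exponential in the number of its inputs. They split the inputs into blocks and compose small conjunctions in several levels, paying exponentially only for the fan-in of each level. The resulting reduction is subexponential, and ETH turns it into a quasipolynomial lower bound.

Our reduction also splits its input into blocks. The difficulty here is that both the hypergraph and its dual have to be written down. We arrange $m$ clauses in three levels of fan-in about $m^{1/3}$. The hypergraph pays for the upper two levels, and its dual pays for the lower two. This gives size roughly $2^{m^{2/3}}$.

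The bound obtained in this way cannot be improved.

**Theorem 2.** *Dual can be solved deterministically in time $n^{O(\sqrt{\log n/\log\log n})}$ and polynomial space.*

The algorithm combines one branching rule of [7] with multiplicative weights in the style of Littlestone and Warmuth [15]. Both theorems carry over to enumeration.

**Corollary 1.** *Let $n=|V|+|\mathcal G|+|\mathrm{Tr}(\mathcal G)|$. The minimal transversals of $\mathcal G$ can be listed in time $n^{O(\sqrt{\log n/\log\log n})}$. Unless ETH fails, they cannot be listed in time $n^{o(\sqrt{\log n/\log\log n})}$.*

## 2 Preliminaries

**Complexity.** Logarithms are to base 2, and $[k]=\{1,\dots,k\}$. We use ETH in the form provided by the Sparsification Lemma [11]: for some $\delta>0$, satisfiability of 3-CNF formulas with $m$ clauses cannot be decided in time $O(2^{\delta m})$.

**Hypergraphs.** A hypergraph on $V$ is a family of subsets of $V$, called edges. A *transversal* is a set that meets every edge. A pair $(\mathcal F,\mathcal G)$ is *cross-intersecting* if each edge of $\mathcal F$ meets each edge of $\mathcal G$. A *witness* for such a pair is a transversal of $\mathcal G$ that contains no edge of $\mathcal F$. The notion is symmetric: $X$ is a witness for $(\mathcal F,\mathcal G)$ if and only if $V\setminus X$ is a witness for $(\mathcal G,\mathcal F)$.

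**(2.1)** *If $\mathcal F\subseteq\mathrm{Tr}(\mathcal G)$, then the pair is cross-intersecting, and $\mathcal F=\mathrm{Tr}(\mathcal G)$ holds if and only if there is no witness.*

*Proof.* The edges of $\mathcal F$ are transversals of $\mathcal G$, which is the first claim. A minimal transversal outside $\mathcal F$ is a witness. Conversely, a minimal transversal contained in a witness lies outside $\mathcal F$. ∎

The *join* of $\mathcal G_1,\dots,\mathcal G_r$ has the edges $G_1\cup\dots\cup G_r$ with $G_i\in\mathcal G_i$. A set misses some edge of the join exactly when it misses some edge of every $\mathcal G_i$. This is our conjunction gadget, and we use it in the following form.

**(2.2)** *A set is a transversal of the join if and only if it is a transversal of at least one $\mathcal G_i$.*

**Routing.** We need a classical fact about switching networks [1].

**(2.3)** *Every permutation of a finite set $P\times Q$ is a product of three permutations, where the first and the last change only the $P$-coordinate and the middle one changes only the $Q$-coordinate. They can be found in polynomial time.*

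*Proof.* Form a bipartite multigraph on two copies of $Q$, with one edge from $q$ to $q'$ for each assignment $(p,q)\mapsto(p',q')$. It is $|P|$-regular, so by Kőnig's theorem it has a proper edge colouring with colour set $P$. If this edge has colour $c$, use $(p,q)\mapsto(c,q)\mapsto(c,q')\mapsto(p',q')$. ∎

## 3 Proof of Theorem 1

We construct a hypergraph with two kinds of minimal transversals. Those of the first kind are so small that we can list them by brute force. Those of the second kind are the solutions of a constraint system. The list of small ones is then complete exactly when the system has no solution.

For this to work, a violated constraint must be detectable on a few vertices, and those vertices must already meet almost all edges. We achieve this with the familiar device of comparing polynomials through their values.

Fix an integer $s\ge4$ and put
$$t=2^s-1,\qquad q=2^{3s},\qquad k=12t^2 .$$
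Then $t$ divides $q-1$, and $q\ge k$. Let $\mathbb K$ be the field with $q$ elements, and fix distinct points $\xi_1,\dots,\xi_k\in\mathbb K$.

A *block system* has $k$ variables and $12t$ constraints. Variable $a\in[k]$ takes its value from a nonempty list $B_a$ of size at most $q^t$, and the lists are pairwise disjoint. A constraint $C$ consists of

- a scope $S_C\subseteq[k]$ of size $2t$,
- a linear subspace $W_C\le\mathbb K^{S_C}$,
- a polynomial $P_{C,y}\in\mathbb K[z]$ of degree less than $t$ for each $a\in S_C$ and $y\in B_a$.

Values $y_a\in B_a$, $a\in S_C$, *satisfy* $C$ if for each $b<t$ the coefficients of $z^b$ in the polynomials $P_{C,y_a}$ form a vector of $W_C$. A *solution* is a set consisting of one value from each list and satisfying all constraints.

**(3.1)** *If the values $y_a$ satisfy $C$, then $(P_{C,y_a}(\xi_j))_{a\in S_C}\in W_C$ for all $j$. Otherwise this holds for at most $t-1$ indices $j$.*

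*Proof.* The first part follows by linearity. For the second, choose a linear form that vanishes on $W_C$ but not on one of the coefficient vectors. Applied to $(P_{C,y_a})_a$, it gives a nonzero polynomial of degree less than $t$. Each $\xi_j$ in question is a root of it. ∎

Our vertex set is $V=B_1\cup\dots\cup B_k$. For a constraint $C$, let $\mathcal G_C$ have as edges the lists $B_a$ with $a\in S_C$, together with the sets
$$E_{C,j,c}=B_j\ \cup\bigcup_{a\in S_C}\{\,y\in B_a : P_{C,y}(\xi_j)\ne c_a\,\}\qquad (j\in[k],\ c\in W_C).$$
Here the index $j$ names both a variable and an evaluation point.

We say that $Y\subseteq V$ *passes $C$ at $j$* if there is $c\in W_C$ such that $P_{C,y}(\xi_j)=c_a$ for all $a\in S_C$ and all $y\in Y\cap B_a$. Otherwise $Y$ *fails $C$ at $j$*. The set $Y$ misses $E_{C,j,c}$ exactly when it misses $B_j$ and passes $C$ at $j$ with the vector $c$. This gives:

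**(3.2)** *$Y$ is a transversal of $\mathcal G_C$ if and only if it meets $B_a$ for every $a\in S_C$ and meets $B_j$ for every $j$ at which it passes $C$.*

The next lemma is what keeps the dual hypergraph small.

**Lemma 1.** *If a transversal $Y$ of $\mathcal G_C$ fails $C$ at some index, then $Y$ contains a transversal of $\mathcal G_C$ with at most $3t$ vertices.*

*Proof.* Choose $y_a\in Y\cap B_a$ for each $a\in S_C$, and let $Y_0$ be the set of these $2t$ vertices.

If they violate $C$, put $Y_1=Y_0$. By (3.1), $Y_1$ passes $C$ at no more than $t-1$ indices.

If they satisfy $C$, then $Y_0$ passes $C$ everywhere. Since $Y$ does not, there are $a\in S_C$ and $y'\in Y\cap B_a$ with $P_{C,y'}\ne P_{C,y_a}$. Put $Y_1=Y_0\cup\{y'\}$. This set can pass only where the two polynomials agree, so again at no more than $t-1$ indices.

In both cases $Y_1$ meets every list in the scope. Hence for each $j$ it passes with at most one vector $c$, and it misses at most $t-1$ edges of $\mathcal G_C$. Add one vertex of $Y$ from each of these edges. The result is a transversal of size at most $(2t+1)+(t-1)=3t$. ∎

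Now let $\mathcal G$ be the join of the hypergraphs $\mathcal G_C$ over all constraints $C$.

**Lemma 2.** *The minimal transversals of $\mathcal G$ with more than $3t$ vertices are exactly the solutions of the block system.*

*Proof.* Let $Y$ be a minimal transversal with $|Y|>3t$. By (2.2), it is a transversal of some $\mathcal G_C$. Lemma 1 and minimality show that $Y$ passes $C$ everywhere, so by (3.2) it meets all $k$ lists.

Any set that meets all lists is a transversal of every $\mathcal G_{C'}$. By minimality, $Y$ therefore has exactly one vertex in each list. Applying Lemma 1 to each $C'$, we see that $Y$ passes every constraint at all $k\ge t$ indices. By (3.1), it is a solution.

Conversely, a solution $Y$ is a transversal of size $k>3t$. A proper subset of $Y$ misses some list $B_j$ and passes every constraint at $j$. By (3.2) and (2.2), it is not a transversal of $\mathcal G$. ∎

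It remains to express 3SAT by a block system. A value holds $t$ field elements, so the whole system holds $\Theta(st^3)$ bits, and we want to use a constant fraction of them. Routing bits through constraints of bounded size would lose a logarithmic factor, as it does in [16]. Our constraints have $2t$ variables, which lets us move data by a Fourier transform instead.

**Lemma 3.** *From a 3-CNF formula $\Phi$ with at most $st^3$ clauses one can compute, in time $2^{O(st)}$, a block system that has a solution if and only if $\Phi$ is satisfiable.*

*Proof.* By repeating literals and clauses, assume that there are exactly $st^3$ clauses with three literals each. Consider the set of *cells*
$$\Omega=\mathbb Z_t\times\mathbb Z_t\times\mathbb Z_t\times[3s].$$
The *block* $(i,j)$ consists of the cells of the form $(i,j,b,e)$. Assign the occurrences of literals bijectively to the cells so that each clause lies within one block.

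An *array* is a map $x:\Omega\to\{0,1\}$. We read each bit as the value of the Boolean variable occurring in its cell. A permutation $\rho$ of $\Omega$ acts on arrays by $\rho x=x\circ\rho^{-1}$. Let $\pi$ be a permutation each of whose cycles consists of all occurrences of one variable. Then $\Phi$ is satisfiable if and only if some array $x$ satisfies all clauses and $\pi x=x$.

Call a permutation *local* if it maps every block to itself, and define
$$\sigma_1(i,j,b,e)=(i+b,j,b,e),\qquad \sigma_2(i,j,b,e)=(i,j+b,b,e).$$
We claim that
$$\pi=\lambda_6\tau_6\lambda_5\tau_5\cdots\lambda_1\tau_1\lambda_0 \tag{1}$$
with local permutations $\lambda_r$ and with $\tau_r\in\{\sigma_1,\sigma_2\}$.

Apply (2.3) with $(b,e)$ as the $P$-coordinate. Then, for each fixed $(b,e)$, apply it again to the middle factor. This writes $\pi$ as a product of two local permutations and three permutations that change only $i$ or only $j$.

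Let $\theta$ exchange the coordinates $i$ and $b$. It is the composition
$$(i,j,b,e)\mapsto(i,j,b-i,e)\mapsto(b,j,b-i,e)\mapsto(b,j,i,e)$$
of a local permutation, $\sigma_1$, and another local permutation. A permutation that changes only $i$ has the form $\theta\lambda\theta$ with $\lambda$ local, so it needs two factors $\sigma_1$. The same argument applies to $j$ and $\sigma_2$. This proves (1).

For arrays $g_1,\dots,g_6$, put $f_1=\lambda_0\lambda_6g_6$ and $f_r=\lambda_{r-1}g_{r-1}$ for $2\le r\le6$. By (1), $\Phi$ is satisfiable if and only if these arrays can be chosen so that $\lambda_6g_6$ satisfies all clauses and
$$g_r=\tau_rf_r\qquad(r=1,\dots,6). \tag{2}$$

Introduce $6t^2$ variables $(r,i,j)$, whose values are the possible restrictions of $g_r$ to the block $(i,j)$. For $r=6$, keep only the values for which $\lambda_6g_6$ satisfies the clauses of that block. These lists are nonempty, because different clauses occupy different cells. Since the $\lambda$'s are local, the restriction of $f_r$ to the block $(i,j)$ is determined by the variable $(r-1,i,j)$, where $r-1$ is read cyclically.

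To express (2), identify $\{0,1\}^{3s}$ with $\mathbb K$, so that an array $f$ has entries $f(i,j,b)\in\mathbb K$. If $\tau_r=\sigma_1$, then (2) says
$$g_r(i,j,b)=f_r(i-b,j,b)\qquad\text{for all } i,j,b.$$
Let $\omega\in\mathbb K$ have multiplicative order $t$. For each $j$, introduce $t$ new variables $p_h\in\mathbb K^{\mathbb Z_t}$, $h\in\mathbb Z_t$, and two constraints:
$$p_h(b)=\sum_i\omega^{hi}f_r(i,j,b)\qquad\text{for all }h,b, \tag{3}$$
$$\omega^{hb}p_h(b)=\sum_i\omega^{hi}g_r(i,j,b)\qquad\text{for all }h,b. \tag{4}$$

Both have the required form. The scope has $2t$ variables, and $W_C$ is the graph of the linear map with matrix $(\omega^{hi})$. In (3) the polynomials are $\sum_bf_r(i,j,b)z^b$ and $\sum_bp_h(b)z^b$, where $0\le b<t$. In (4) they are $\sum_bg_r(i,j,b)z^b$ and $\sum_b\omega^{hb}p_h(b)z^b$. Each depends on the value of a single variable.

Values $p_h$ satisfying (3) and (4) exist if and only if
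$$\sum_i\omega^{hi}g_r(i,j,b)=\sum_i\omega^{hi}f_r(i-b,j,b)\qquad\text{for all }h,b.$$
The Vandermonde matrix $(\omega^{hi})$ is invertible, so this is exactly (2) for the given $r$ and $j$. If $\tau_r=\sigma_2$, exchange the roles of $i$ and $j$.

Altogether we have $12t^2$ variables, each with at most $q^t$ values, and $12t$ constraints. ∎

We can now finish the proof of Theorem 1. Given $\Phi$ with $m$ clauses, take the least $s\ge4$ with $st^3\ge m$, so that $st^3=\Theta(m)$. Build the block system of Lemma 3 and its hypergraph $\mathcal G$. Let $\mathcal F$ consist of the minimal transversals of $\mathcal G$ with at most $3t$ vertices. Then:

- **(A)** $|V|\le kq^t=2^{O(st)}$ and $|\mathcal G|\le(2t+kq^{2t})^{12t}=2^{O(st^2)}$.
- **(B)** Only $2^{O(st^2)}$ subsets of $V$ have at most $3t$ vertices. Hence $(\mathcal F,\mathcal G)$ has size $n=2^{O(st^2)}$ and can be computed in time $2^{O(st^2)}=2^{o(m)}$.
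- **(C)** By Lemmas 2 and 3, $\mathcal F=\mathrm{Tr}(\mathcal G)$ if and only if $\Phi$ is unsatisfiable.

The function $L^{3/2}/\sqrt{\log L}$ is increasing for $L\ge2$, and $\log(st^2)=\Theta(s)$. So (B) gives
$$\log n\cdot\sqrt{\frac{\log n}{\log\log n}}=O\!\left(\frac{(st^2)^{3/2}}{\sqrt s}\right)=O(st^3)=O(m).$$
An algorithm for Dual with running time $O\big(n^{\varepsilon\sqrt{\log n/\log\log n}}\big)$ would therefore decide $\Phi$ in time $2^{o(m)}+O(2^{c\varepsilon m})$, where $c$ is an absolute constant. For small $\varepsilon$ this contradicts ETH. ∎

## 4 Proof of Theorem 2

The inclusion $\mathcal F\subseteq\mathrm{Tr}(\mathcal G)$ can be checked in polynomial time. By (2.1), it suffices to find a witness for a cross-intersecting pair whenever one exists.

We decide the vertices one at a time, and each decision has a default. We follow a witness that takes the default whenever possible. Every exception then comes with an edge that explains it, and cross-intersection forces such edges to overlap heavily. The first stage below collects exceptions of one kind, and the second stage uses them to predict the remaining decisions.

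Increasing $n$ if necessary, assume that $n=2^L$ with an integer $L\ge6$. Put
$$\gamma=\frac1{32\lceil L^{1/4}\rceil},\qquad R=\big\lceil\sqrt{L\log L}\,\big\rceil,\qquad \hat p=\max\{p,1/n\}\ \text{ for }p\in[0,1].$$
Note that $1/n\le\gamma\le1/64$.

**The search tree.** A node carries disjoint sets $A$ and $Z$ of *accepted* and *rejected* vertices. Both are empty at the root. A node is a leaf if every edge of $\mathcal F$ meets $Z$, or if every edge of $\mathcal G$ meets $A$. At a leaf we test whether $V\setminus Z$ or $A$ is a witness.

At any other node there are edges $F\in\mathcal F$ avoiding $Z$ and $G\in\mathcal G$ avoiding $A$. A vertex of $F\cap G$ is undecided, so we may let $v$ be the first undecided vertex.

A rule specifies a default decision for $v$ and a number $p\in[0,1]$. The default child gets the *share* $1-\hat p/2$. The opposite decision is an *exception*, and it gets the share $\hat p/2$ unless stated otherwise. The *cost* of a step is the negative logarithm of its share. Thus a default costs at most $\hat p\le p+1/n$, and an exception costs $\log(2/\hat p)$. The terms $1/n$ add up to at most 1 along any path, so we omit them in the estimates.

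**First stage.** We maintain sets $J\subseteq A$ and $I\subseteq Z$, initially empty. Each of their elements has a positive integer *score* $u(v)$, and $u(S)$ denotes the total score of a set $S$. The edges have weights
$$w(F)=2^{\,u(F\cap J)-|F\cap Z|}\quad(F\in\mathcal F),\qquad w(G)=2^{\,u(G\cap I)-|G\cap A|}\quad(G\in\mathcal G).$$
Let $\alpha$ be the fraction of the total weight $w(\mathcal F)$ carried by edges containing $v$. Define $\beta$ in the same way for $\mathcal G$.

- **(R1)** If $\alpha\le\gamma$, the default is to reject and $p=\alpha$. An exception puts $v$ into $J$ with score $1+\lfloor\log(\gamma/\hat\alpha)\rfloor$.
- **(R2)** If $\beta\le\gamma<\alpha$, the default is to accept and $p=\beta$. An exception puts $v$ into $I$ with score $1+\lfloor\log(\gamma/\hat\beta)\rfloor$.
- **(R3)** If $\alpha,\beta>\gamma$, the default is to accept and $p=1$.

The stage ends as soon as $u(J)\ge L/\gamma$ or $u(I)\ge L/\gamma$. We describe the second stage for the case $u(J)\ge L/\gamma$. In the other case, exchange $\mathcal F$ with $\mathcal G$, accepting with rejecting, and $J$ with $I$.

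**Second stage.** Give every edge of $\mathcal G$, including those that meet $A$, a new weight $w'(G)=1$. Whenever a vertex is accepted in this stage, set the weights of the edges containing it to 0. Now let $\beta$ be the fraction of $w'(\mathcal G)$ carried by edges containing $v$. Call an edge of $\mathcal F$ *live* if it avoids $Z$, and let $\eta$ be the fraction of live edges containing $v$. Both fractions are defined at every node that is not a leaf.

- **(R4)** If $\beta\le1-32\gamma$, the default is to accept and $p=\beta$. An exception multiplies the weights of the edges containing $v$ by $2^{d(v)}$, where $d(v)=\max\{1,\lfloor\log(1/\hat\beta)\rfloor\}$.
- **(R5)** If $\beta>1-32\gamma$, the default is to reject and $p=\eta$. If $\eta\ge2^{-R}$, there is a single exception child as usual. If $\eta<2^{-R}$, there is instead one exception child for each $G\in\mathcal G$ with $v\in G$ and $G\cap A=\emptyset$. That child accepts $v$, rejects all of $G\setminus\{v\}$, and gets the share $1/(2n^2)$.

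We call the last kind of exception a *split*. This is the branching rule taken from [7]. At every node, the shares of the children add up to at most 1.

**A path to a witness.** Call a node *good* if some witness $X$ satisfies $A\subseteq X\subseteq V\setminus Z$. Suppose that the root is good. Starting there, move to the default child if it is good, and to a good exception child otherwise.

Such a child always exists. This is clear except for a split. In that case take a witness $X'$ for the current node. As the default child is not good, $v\in X'$ and $X'\setminus\{v\}$ is not a witness. So some $G\in\mathcal G$ satisfies $G\cap X'=\{v\}$, and the child belonging to $G$ is good.

The path ends in a good leaf. If all edges of $\mathcal F$ meet $Z$ there, then $V\setminus Z$ is a witness. If all edges of $\mathcal G$ meet $A$, then $A$ is a witness. Fix a witness $X$ obtained in this way. It agrees with every decision on the path. From now on we consider only this path.

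**(4.1)** *If $j$ is the current vertex of an accepting exception, then some $G_j\in\mathcal G$ satisfies $G_j\cap X=\{j\}$. If $i$ is the current vertex of a rejecting exception, then some $F_i\in\mathcal F$ satisfies $F_i\setminus X=\{i\}$. For any such $i$ and $j$, we have $j\in F_i$ or $i\in G_j$.*

*Proof.* The set $X\setminus\{j\}$ agrees with the default child at the step for $j$, so it is not a witness. It contains no edge of $\mathcal F$, and hence it misses an edge $G_j$ of $\mathcal G$. The second claim is symmetric. Finally, $F_i\cap G_j$ is nonempty. An element of it that lies in $X$ equals $j$, and one that lies outside $X$ equals $i$. ∎

**Lemma 4.** *The first stage costs $O(L^{5/4}\log L)$. If it ends with $u(J)\ge L/\gamma$, then every $F\in\mathcal F$ with $|F\setminus X|\le1$ satisfies $u(F\cap J)\le8\gamma\,u(J)$.*

*Proof.* Each score lies between 1 and $L$. Hence $|J|\le u(J)\le2L/\gamma$ throughout, and the same holds for $I$.

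Putting $v$ into $J$ multiplies $w(\mathcal F)$ by at most $1+2^{u(v)}\alpha\le1+2\gamma$. Rejecting $v$ multiplies it by $1-\alpha/2$. No other step changes it. Since $\log(1+2\gamma)\le3\gamma$, we have at all times
$$\log w(\mathcal F)\ \le\ L+3\gamma|J|-\frac12\sum_{\text{rejections}}\alpha\ \le\ 7L-\frac12\sum_{\text{rejections}}\alpha. \tag{5}$$
Before each step some edge of $\mathcal F$ avoids $Z$, so after the step $w(\mathcal F)\ge1/2$. The sum in (5) is therefore $O(L)$. By symmetry, so is the sum of $\beta$ over all acceptances.

It follows that the defaults in (R1) and (R2) cost $O(L)$ in total. Each use of (R3) costs 1 and contributes more than $\gamma$ to one of the two sums, so these steps cost $O(L/\gamma)$. An exception in (R1) or (R2) costs at most $u(v)+1+\log(1/\gamma)$. Together these exceptions cost $O\big((L/\gamma)\log(1/\gamma)\big)=O(L^{5/4}\log L)$.

For the second claim, $|F\setminus X|\le1$ implies $|F\cap Z|\le1$. So (5) gives $u(F\cap J)\le7L+1\le8L\le8\gamma\,u(J)$. ∎

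If the path enters the second stage, we may assume by symmetry that $u(J)\ge L/\gamma$. Lemma 4, applied to $F_i$, and (4.1) then give the following.

**(4.2)** *If $i$ is rejected by an exception in (R4), then the vertices $j\in J$ with $i\in G_j$ have total score at least $(1-8\gamma)\,u(J)$.*

The algorithm does not know the edges $G_j$. They serve only to bound the cost of the path.

**Lemma 5.** *The second stage costs $O\big(L^{3/2}/\sqrt{\log L}\big)$.*

*Proof.* For $j\in J$ we have $G_j\cap X=\{j\}$, so $G_j$ contains no vertex accepted in the second stage. Its weight therefore stays positive. Consider
$$\Psi=\log w'(\mathcal G)-\sum_{j\in J}\frac{u(j)}{u(J)}\log w'(G_j).$$
Initially $\Psi\le L$, and $\Psi\ge0$ at all times. It changes in only two ways.

Accepting $v$ leaves the weights $w'(G_j)$ unchanged, and it decreases $\Psi$ by $\log\frac1{1-\beta}\ge\beta$.

An exception in (R4) increases the sum in $\Psi$ by at least $(1-8\gamma)\,d(v)$, by (4.2). It increases the first term by $\log\big(1+(2^{d(v)}-1)\beta\big)$. If $d(v)=1$, this is at most $\log(2-32\gamma)\le1-16\gamma$. If $d(v)\ge2$, then $2^{d(v)}\beta\le1$, and it is at most $1\le d(v)/2$. In both cases $\Psi$ decreases by at least $8\gamma\,d(v)$.

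Thus $\Psi$ never increases, and we obtain three bounds.

- The defaults in (R4) cost $O(L)$.
- The exceptions in (R4) cost at most $d(v)+2\le3d(v)$ each, hence $O(L/\gamma)$ in total.
- Each exception in (R5) decreases $\Psi$ by more than $\log\frac1{32\gamma}\ge\frac14\log L$. So there are at most $4L/\log L$ of them. Those that are not splits cost at most $R+1$ each.

For the remaining steps we count live edges. Their number starts at no more than $n$, never increases, and is positive until the last step.

A default in (R5) multiplies this number by $1-\eta$. So these defaults cost $O(L)$ in total.

After a split along $G$, every live edge avoids $G\setminus\{v\}$. It still meets $G$, and hence it contains $v$. The number of live edges is thus multiplied by at most $\eta<2^{-R}$. So there are at most $L/R+1$ splits, each of cost $2L+1$.

Altogether the cost is
$$O\Big(\frac L\gamma+\frac{RL}{\log L}+\frac{L^2}R\Big)=O\Big(\frac{L^{3/2}}{\sqrt{\log L}}\Big).\qquad∎$$

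By Lemmas 4 and 5 there is an absolute constant $c$ with the following property. If a witness exists, then one is found at a leaf of total cost at most
$$D=\big\lceil cL^{3/2}/\sqrt{\log L}\,\big\rceil .$$

The algorithm visits, depth first, all nodes of total cost at most $D$. These are the nodes for which the product of the shares along the path is at least $2^{-D}$. At each depth the products add up to at most 1, and the depth is at most $n$. So at most $(n+1)2^D$ nodes are visited.

Each weight is zero or a power of two with polynomially bounded exponent. All fractions and products can therefore be computed exactly, in polynomial time per node and in polynomial space. This proves Theorem 2. ∎

*Proof of Corollary 1.* Start with $\mathcal F=\emptyset$. As long as the algorithm above finds a witness, shrink it to a minimal transversal and add that to $\mathcal F$. By (2.1), this lists $\mathrm{Tr}(\mathcal G)$ within the stated time.

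Conversely, given an instance $(\mathcal F,\mathcal G)$, run a listing algorithm on $\mathcal G$ for as many steps as it would be allowed if $\mathcal F=\mathrm{Tr}(\mathcal G)$. Answer yes if and only if it halts with output $\mathcal F$. Theorem 1 now gives the lower bound. ∎

## 5 Conclusion

The reduction in Section 3 uses ETH only in its last step. Without any hypothesis, it shows that a polynomial algorithm for Dual would solve 3SAT in time $2^{O(m^{2/3}\log^{1/3}m)}$.

The two proofs balance the same quantities. In the hard instances, a solution consists of about $L/\log L$ values of about $\sqrt{L\log L}$ bits each. These numbers match the bound on the number of exceptions in (R5) and the threshold $R$. Our arguments do not determine the constant in the exponent, and the hard instances have $2^{\Theta(\sqrt{L\log L})}$ vertices. This leaves two questions.

**Problem 1.** Determine the best constant in the exponent of Theorem 2 under the Strong Exponential Time Hypothesis.

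**Problem 2.** Is Dual in P when the number of vertices is polylogarithmic in the number of edges?

The lower bound also reaches problems that do not mention hypergraphs. Kanté, Limouzy, Mary and Nourine [13] proved that the minimal dominating sets of a graph can be listed in output-polynomial time if and only if the minimal transversals of a hypergraph can. By Corollary 1, neither is possible under ETH. Likewise, ETH rules out polynomial algorithms for all the problems from logic and database theory that are shown in [3, 4] to be polynomially equivalent to Dual.
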